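# Rational points on intersections of two quadrics over global fields of characteristic two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X ⊂ Pⁿ be a smooth complete intersection of two quadrics over a global field of characteristic 2. For n = 4 we prove that the rational points of X are dense in the Brauer–Manin set. For n ≥ 5 we prove the Hasse principle and weak approximation. We also show that the Brauer–Manin obstruction controls the existence of zero-cycles of degree one on geometrically rational surfaces over global fields of characteristic p, including at the prime p.

## 1. Introduction

Let k be a global field and X ⊂ Pⁿ, n ≥ 4, a smooth complete intersection of two quadrics. A conjecture going back to Colliot-Thélène and Sansuc predicts that X(k) is dense in the Brauer–Manin set $X(\mathbf A_k)^{\rm Br}$.

### Previous results

- **Number fields.** Salberger and Skorobogatov [SS] proved the conjecture for n = 4 when X(k) ≠ ∅. Wei [We] recently settled n = 6.
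- **Function fields of odd characteristic.** Tian proved the conjecture for n ≥ 5 [T1]. For n = 4 he proved that a nonempty Brauer–Manin set implies a rational point [T2]. He records Colliot-Thélène's observation that the argument of [SS] then gives density.
- **Characteristic 2.** Points exist for n ≥ 8 by Tsen–Lang. For n = 4, Tian and Zhang [TZ] proved weak approximation at places of good reduction with at least 13 residue classes, assuming that a rational point exists.

The existence theorem in [T2] comes from a theorem on zero-cycles at primes ℓ ≠ p. That theorem gives no information about the existence of points on a quartic surface when p = 2. The recent preprints [P1, P2], of which I have seen only excerpts, pursue the same conjecture on zero-cycles, which is formulated for ℓ ≠ p.

### New results

**Theorem 1.** *Let k be a global field of characteristic 2 and X ⊂ Pⁿ a smooth complete intersection of two quadrics over k.*

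(a) *If n = 4, then X(k) is dense in $X(\mathbf A_k)^{\rm Br}$.*

(b) *If n ≥ 5, then X(k) is dense in $X(\mathbf A_k)$.*

We do not assume that X has a rational point. There is no restriction on the constant field or on the places of bad reduction.

**Theorem 2.** *Let X be a smooth projective geometrically rational surface over a global field k of characteristic p > 0. Suppose there are zero-cycles $z_v$ of degree 1 on $X_{k_v}$, one for each place v, such that $(z_v)$ is orthogonal to Br X. Then X has a zero-cycle of degree 1.*

Under this hypothesis, [T2] gives a zero-cycle whose degree is a power of p.

Alexeev and Schreieder [AS, Theorem 1.2] proved that a smooth cubic surface over any field has a rational point if it has a zero-cycle of degree 1. This gives the following corollary, which goes beyond [T2] and [AS] in characteristic 3.

**Corollary 3.** *A smooth cubic surface over a global function field has a rational point if its Brauer–Manin set is nonempty.*

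### Method

A pencil of quadrics in characteristic 2 cannot be diagonalized. Katsura and Kondō [KK], building on Bhosle, study it through its pencil of alternating forms. They describe the rulings by an Artin–Schreier cover, obtained by factoring binary quadratic forms. We apply this idea over global fields in §3. It yields the norm equation that governs approximation for n = 4. It also controls hyperplane sections of quadratic line complexes (n = 5) for all three types of pencil in [KK].

The approximation argument in §6 follows the strategy of [SS]. It uses the reflections of Amer and Brumer, and strong approximation as in [HW].

The first rational point comes from Theorem 2, whose proof (§§4–5) does not use pencils. Like [T2], it rests on a theorem of Kollár and Tian. We replace ℓ-adic cohomology by Bloch's K₂-complex [Bl] and the descent of Colliot-Thélène and Sansuc [CTS], both of which work at p.

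## 2. Quoted results

For a field E we write $E_s$ for a separable closure and $\Gamma_E$ for its Galois group. We put ${\rm Br}_1X=\ker({\rm Br}\,X\to{\rm Br}\,X_{k_s})$. Besides class field theory and other standard facts, we use the following results.

**(A)** [Co] A smooth projective geometrically rational surface over a separably closed field is obtained from P² or a Hirzebruch surface by successively blowing up rational points.

**(B)** [CT, Su; see also Ka] Let Y be a geometrically integral E-variety with a smooth E-point. Put $\mathcal K=K_2(E_s(Y))/K_2(E_s)$. Then $\mathcal K^{\Gamma_E}=K_2(E(Y))/K_2(E)$ and $H^1(\Gamma_E,\mathcal K)=0$.

**(C)** [KT, Theorem 7] Let 𝒳 be a smooth projective geometrically integral variety over a finite field F. Suppose that its tangent bundle pulls back to 𝒪 ⊕ (ample) along some morphism $\mathbf P^1\to\mathcal X_{\bar F}$. Then every Galois-invariant class of one-cycles modulo algebraic equivalence on $\mathcal X_{\bar F}$ comes from a one-cycle on 𝒳.

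**(D)** [CP] A projective threefold over a finite field has a projective resolution that is an isomorphism over the regular locus.

**(E)** [dJS] A smooth projective geometrically rational surface over the function field of a curve over an algebraically closed field has a rational point.

**(F)** (Springer and Amer–Brumer; [EKM, 17.14 and 18.5]) In any characteristic, an intersection of two quadrics with a closed point of odd degree has a rational point.

**(G)** [DD, §§2–3] In characteristic 2, the singular quadrics containing a smooth intersection of two quadrics in P⁴ are given by the zeros of the half-discriminant. This is a binary quintic with five distinct geometric roots.

## 3. Pencils in characteristic two

In this section k is an infinite field of characteristic 2, and $X=\{q_0=q_1=0\}\subset \mathbf P(V)=\mathbf P^n$ is a smooth complete intersection. The polar forms $b_0,b_1$ are alternating. Put $q_s=q_0+sq_1$ and $b_s=b_0+sb_1$. The subscripts 0 and 1 always refer to the two given forms.

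### Radicals

**Lemma 3.1.** *Work over $\bar k$. Let q be a nonzero member of the pencil, with polar form b.*

1. *If n = 4, then rad b has dimension 1.*
2. *If n = 5, then b is nondegenerate for all but at most three quadrics of the pencil. For the exceptional ones, rad b has dimension 2 and contains a unique line on which q vanishes.*

*Proof.* A point of X in P(rad b) would be singular on X. Every plane meets X, so dim rad b ≤ 2. Since b has even rank, (1) follows.

Suppose dim rad b = 2. The restriction of q to rad b is the square of a linear form. It is nonzero, since otherwise the line P(rad b) would meet X.

It remains to show that the Pfaffian, a binary cubic, is nonzero when n = 5. If it vanished, the lines P(rad b) would sweep out an irreducible closed subvariety disjoint from X. This subvariety has dimension at most 1, so all the radicals coincide. The induced pencil on the four-dimensional quotient has a degenerate member. That member has a radical of dimension at least 4 on V, a contradiction. ∎

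The Pfaffian may have three, two or one distinct roots. These are the three types in [KK]. The next lemma covers all of them.

**Lemma 3.2.** *For n = 5, the half-discriminant of the generic hyperplane section of X is irreducible over the function field of the dual projective space.*

*Proof.* Let I be the variety of pairs (Q, H), with Q in the pencil and H a hyperplane such that Q ∩ H is singular.

Suppose b is nondegenerate, and write $H=x^\perp$. The radical of $b|_H$ is spanned by x, so Q ∩ H is singular exactly when q(x) = 0. The corresponding part of I is therefore the image of a family of smooth quadrics over an open subset of P¹. It is irreducible.

Suppose b is degenerate and H misses the unique singular point of Q. Then the radical of $b|_H$ is a line on which q is nonzero, so Q ∩ H is smooth. These finitely many Q thus contribute nothing over the generic H.

Hence the zero set of the generic half-discriminant is irreducible. The generic hyperplane section is smooth, so its half-discriminant is separable by (G). ∎

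**Lemma 3.3.** *If n = 4 and the half-discriminant is irreducible, then $H^1(k,{\rm Pic}\,X_{k_s})=0$.*

*Proof.* This is a standard lattice computation. Let $P={\rm Pic}\,X_{k_s}$ and let H be the hyperplane class. The ten conic classes form five pairs $\{C_i,H-C_i\}$, cut out by the rulings of the five singular quadrics.

The vectors $C_i-H/2$ are a basis of a lattice Λ. The Galois group acts on it by signed permutations, transitively on the indices. The root lattice $\Lambda_0=H^\perp\subset P$ consists of the vectors with even coordinate sum. We have exact sequences
$$0\to\Lambda_0\to P\xrightarrow{\ \cdot H\ }\mathbf Z\to0,\qquad 0\to\Lambda_0\to\Lambda\to\mathbf Z/2\to0 .$$
Thus $H^1(P)$ is the cokernel of $\mathbf Z\to H^1(\Lambda_0)$. The module Λ is induced from a sign character of a subgroup of index 5.

If the character is trivial, then $H^1(\Lambda)=0$ and Λ has an invariant vector with odd coordinate sum. So $H^1(\Lambda_0)=0$.

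Otherwise $H^1(\Lambda)=\mathbf Z/2$, so $H^1(\Lambda_0)$ has order at most 4. Also Λ has no nonzero invariants, so $P^{\Gamma_k}=\mathbf ZH$. Since H² = 4, the image of Z in $H^1(\Lambda_0)$ has order 4. ∎

### The Artin–Schreier algebra of rulings

For the rest of §3, let n = 4 and let e ∈ V represent a k-point of X. Choose the basis of the pencil so that $q_1=0$ is smooth. Let f(s) be the half-discriminant of $q_s$, scaled to be monic of degree 5. Put $A=k[s]/(f)$ and let θ be the class of s.

Choose coordinates with e = (1,0,0,0,0), $x_1=b_0(e,x)$ and $x_2=b_1(e,x)$. Then
$$q_s=x_0(x_1+sx_2)+r_s(x_1,x_2,x_3,x_4),$$
where $r_s$ has degree at most 1 in s. The form induced by $q_s$ on $e^\perp/e$ is
$$\phi_s(x_2,x_3,x_4)=r_s(sx_2,x_2,x_3,x_4).$$
Each specialization of $q_s$ is the orthogonal sum of a hyperbolic plane and the corresponding specialization of $\phi_s$. The conics $\phi_s=0$, together with the analogous conic for $q_1$ at infinity, form a conic bundle over P¹. It is smooth outside f = 0.

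By Lemma 3.1, the polar form of $\phi_\theta$ has a radical of rank one. Since f(θ) = 0, the form $\phi_\theta$ vanishes on this radical. The quotient is a nondegenerate binary form. Hence, in suitable coordinates α, β, α′ over A,
$$\phi_\theta=\gamma(\alpha^2+\alpha\beta+\varepsilon\beta^2),\qquad \gamma\in A^*,\ \varepsilon\in A. \tag{1}$$
Let $L=A[\omega]/(\omega^2+\omega+\varepsilon)$, an étale algebra, and let $N=N_{L/A}$. Then
$$q_\theta=\lambda\mu+\gamma N(\nu),\qquad \mu=b_\theta(e,\cdot), \tag{2}$$
for A-linear maps $\lambda:V_A\to A$ and $\nu:V_A\to L$.

Suppose $q_\theta(x)=0$, and let w be any vector. Evaluating (2) at $\mu(x)w+\mu(w)x\in\ker\mu$ gives
$$\mu(x)\,\mu\big(q_\theta(w)x+b_\theta(x,w)w\big)=\gamma N\big(\mu(x)\nu(w)+\mu(w)\nu(x)\big). \tag{3}$$

### Polynomial solutions

Let $M_d$ be the variety of x ∈ V[s] of degree at most d with $q_s(x)=0$. Thus $M_0$ is the affine cone over X. For a constant vector w with $q_1(w)=0$, put
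$$\rho_w(x)=q_0(w)x+b_s(x,w)w .$$
Direct calculation gives $q_s(\rho_wx)=q_0(w)^2q_s(x)$, $\rho_w^2=q_0(w)^2$ and $\rho_{tw}=t^2\rho_w$.

Let $x=ws^d+w's^{d-1}+\cdots\in M_d$ with d ≥ 1. The top two coefficients of $q_s(x)$ give $q_1(w)=0$ and $q_0(w)=b_1(w,w')$. It follows that $\rho_wx$ has degree at most d − 1. This defines a morphism
$$T_d:M_d\to M_{d-1},\qquad x\mapsto\rho_wx .$$

Put $u_x=b_s(e,x)=x_1+sx_2$. For a field E ⊃ k, call $x\in M_d(E)$ *good* if

- $u_x$ has degree d + 1 and is prime to f, and
- x(a) and e are linearly independent for every $a\in\bar E$.

**Lemma 3.4.** *If $x\in M_d(E)$ is good, there is a good $x'\in M_{d+1}(E)$ with*
$$T_{d+1}x'\in E^*x,\qquad u_x(\theta)\,u_{x'}(\theta)\in\gamma N\big((L\otimes E)^*\big).$$

*Proof.* Let $w_0$ be the leading coefficient of x, so that $b_1(e,w_0)\ne0$. The cone $q_1=0$ is geometrically integral of dimension 4. Its E-points are dense because it contains e. Choose an E-point w of this cone such that:

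1. $q_0(w)\,b_1(w_0,w)\,b_1(e,w)\neq0$;
2. w lies in none of the planes ⟨e, x(a)⟩, $a\in\bar E$;
3. $q_0(w)u_x+b_s(x,w)b_s(e,w)$ vanishes at no root of f.

Each condition holds on a dense open subset. This is clear for condition 1. The planes in condition 2 sweep out a set of dimension at most 3. If condition 3 failed identically at some root of f, a nonzero member of the pencil would be a product of two linear forms, contrary to Lemma 3.1.

Put $x'=\rho_wx$. The polynomial in condition 3 is $u_{x'}$, and it has degree d + 2 by condition 1. Conditions 1 and 2 show that x′(a) and e are independent. So x′ is good.

The leading coefficient of x′ is tw, where $t=b_1(w_0,w)$. Hence $T_{d+1}x'=t^2q_0(w)^2x$. The norm relation is (3). ∎

Let W be the variety of pairs (u, z) such that:

- u is a polynomial of degree exactly 4, prime to f;
- $z=(x_2,x_3,x_4)$ is a triple of polynomials of degree at most 3, and z(a) ≠ 0 at every root a of u;
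- u divides $\phi_s(z)$.

Let W° be the open subset where $x_2$ has degree 3.

**Lemma 3.5.** *The projection π(u, z) = u is smooth. There is a morphism $\Psi:W^\circ\to M_0$ with the following property. For every good $x\in M_3$, the pair $(u_x,(x_2,x_3,x_4))$ lies in W° and is sent to $T_1T_2T_3x$.*

*Proof.* At a geometric point, the derivative in z of the equation $\phi_s(z)\equiv0 \pmod u$ is a linear form over the ring of polynomials modulo u. It is surjective, because z(a) is a smooth point of the conic at each root a of u. So π is smooth.

Given (u, z) ∈ W°, rescale z so that $x_2$ and u have the same leading coefficient. Put
$$x_1=u+sx_2,\qquad x_0=r_s(x_1,\dots,x_4)/u .$$
The division is exact since $x_1\equiv sx_2 \pmod u$. Both polynomials have degree at most 3. This defines a morphism $W^\circ\to M_3$, and Ψ is its composite with $T_1T_2T_3$.

If x is good, then $x_2$ has degree 3 and the same leading coefficient as $u_x$. A common zero a of $u_x,x_2,x_3,x_4$ would make x(a) a multiple of e. So the associated pair lies in W°, and the construction recovers x from it. ∎

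## 4. Descent

In §§4–5, k is any global function field and X is a smooth projective geometrically rational surface over k. Put $P={\rm Pic}\,X_{k_s}$.

Let U ⊂ X be the complement of a divisor, and let D be the group of divisors on $X_{k_s}$ supported outside U. We take U small enough that D → P is onto. Its kernel is $R=k_s[U]^*/k_s^*$. Functions are evaluated on zero-cycles by taking norms.

The next lemma is a form of the descent theorem of [CTS]. We include the proof to show that it applies at p.

**Lemma 4.1.** *Let $(z_v)$ be a family of zero-cycles of degree 1 on the $U_{k_v}$, orthogonal to ${\rm Br}_1X$. Let $\Sigma_0$ be a finite set of places. After replacing $z_v$ by a point of $U(k_v)$ for all v outside some finite set containing $\Sigma_0$, there are $\Gamma_k$-equivariant homomorphisms*
$$R\to k_s[U]^*,\quad r\mapsto g_r,\qquad\text{and}\qquad\psi_v:D\to(k_s\otimes_k k_v)^*,$$
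*such that ${\rm div}\,g_r=r$ and $g_r(z_v)=\psi_v(r)$ for all r and v.*

*Proof.* Let α lie in the finite group $H^1(k,P)$. Since $H^3(k,k_s^*)=0$, the class $\partial\alpha\in H^2(k,R)$ lifts to some $\beta_\alpha\in H^2(k,k_s[U]^*)$. This lift maps to zero in $H^2(k,D)$, so it defines a class in ${\rm Br}_1X$.

For almost all v, these finitely many classes vanish on every zero-cycle of $X_{k_v}$. For almost all v, a fixed model of U has an integral point, by Lang–Weil and Hensel's lemma. Replace $z_v$ by such a point outside a large finite set. The family remains orthogonal to every $\beta_\alpha$.

Let $\mathbf I$ be the direct limit of the idèle groups of the finite separable extensions of k, and let $\mathbf C=\mathbf I/k_s^*$. The map $g\mapsto(g(z_v))_v$ sends $k_s[U]^*$ to $\mathbf I$. It is the identity on constants, because the $z_v$ have degree 1. It therefore induces an equivariant map $\chi:R\to\mathbf C$.

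The obstruction to extending χ equivariantly to D lies in $H^1(k,{\rm Hom}(P,\mathbf C))$. By Tate–Nakayama duality, this group is dual to $H^1(k,P)$. Up to sign, the obstruction pairs with α to give
$${\rm inv}(\chi_*\partial\alpha)=\sum_v{\rm inv}_v\,\beta_\alpha(z_v)=0 .$$
So χ extends to D.

Since D is a permutation module, Hilbert's Theorem 90 lets us lift the extension to an equivariant map $\psi=(\psi_v):D\to\mathbf I$. For each r there is a unique function $g_r$ with divisor r and $(g_r(z_v))_v=\psi(r)$. By uniqueness, $r\mapsto g_r$ is an equivariant homomorphism. ∎

## 5. Proof of Theorem 2

Move the cycles $z_v$ into U and apply Lemma 4.1. We will construct a Galois-invariant one-cycle class on a model of X and apply (C).

### Framed zero-cycles

Let E/k be a separable field extension. For a line bundle ℒ and a zero-cycle $z=\sum n_xx$ on $X_{E_s}$, define the line
$$\mathcal L[z]=\bigotimes_x N_{E_s(x)/E_s}(\mathcal L|_x)^{\otimes n_x}.$$
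A rational section t of ℒ that is invertible along z gives a nonzero element t[z] of this line.

A *framing* of z is a family of nonzero elements $\tau_d\in\mathcal O(d)[z]$, for d ∈ D, such that
$$\tau_{d+d'}=\tau_d\otimes\tau_{d'},\qquad \tau_r=g_r^{-1}[z]\quad(r\in R).$$
Here $g_r^{-1}$ is a nowhere vanishing section of 𝒪(r).

Since P is free, every z has a framing. Framed cycles form a group $\tilde Z(E_s)$, with an exact sequence of $\Gamma_E$-modules
$$0\to{\rm Hom}(P,E_s^*)\to\tilde Z(E_s)\to Z_0(X_{E_s})\to0. \tag{4}$$
Put $\tilde Z(E)=\tilde Z(E_s)^{\Gamma_E}$. This is functorial in E over k, because $r\mapsto g_r$ is equivariant. The formula $\tau_d=\psi_v(d)^{-1}\cdot1[z_v]$ defines an element $\tilde z_v\in\tilde Z(k_v)$ of degree 1.

Let $\mathcal C(E)=\bigoplus_C E(C)^*$, the sum over integral curves $C\subset X_E$, written additively. For $h\in E_s(C)^*$, choose a rational section t of ℒ on the normalization of C whose divisor is disjoint from that of h. As in the Deligne pairing, put
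$$\langle\mathcal L,h\rangle=h({\rm div}\,t)^{-1}\;t[{\rm div}\,h]\ \in\ \mathcal L[{\rm div}\,h].$$
By Weil reciprocity this does not depend on t. It is multiplicative in ℒ and in h. Taking $t=g_r^{-1}$ shows that the elements ⟨𝒪(d), h⟩ form a framing of div h. We obtain a homomorphism
$$\delta:\mathcal C(E)\to\tilde Z(E),$$
compatible with separable field extensions.

**Lemma 5.1.** *If X(E) ≠ ∅, the following sequence is exact, where the first map is the tame symbol:*
$$K_2(E(X))\to\mathcal C(E)\xrightarrow{\ \delta\ }\tilde Z(E)\xrightarrow{\deg}\mathbf Z .$$

*Proof.* First suppose $E=E_s$. Let $(h_C)$ be the tame symbol of {a, b}. We claim that $\prod_C\langle\mathcal L,h_C\rangle=1$.

We may assume that ℒ is very ample. Choose a section t whose divisor H is smooth and irreducible, is not a component of div a or div b, and avoids the points where two distinct such components meet. The factors $t[{\rm div}\,h_C]$ multiply to 1, since $\sum{\rm div}\,h_C=0$.

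At a point x ∈ H ∩ C of intersection multiplicity i, write a and b as units times powers of a local equation of C. This shows that the tame symbol of $\{a|_H,b|_H\}$ at x is $h_C(x)^i$. Reciprocity on H now gives $\prod_Ch_C(H\cdot C)=1$. This proves the claim, so the sequence is a complex.

By (A) and the projective bundle and blow-up formulas, the Gersten complex
$$K_2(E_s(X))\to\mathcal C(E_s)\to Z_0(X_{E_s})$$
has cohomology groups $K_2(E_s)$, $P\otimes E_s^*$ and Z (see [Bl]). On the middle group, δ induces
$$P\otimes E_s^*\to{\rm Hom}(P,E_s^*),\qquad C\otimes a\mapsto(\mathcal L\mapsto a^{-\mathcal L\cdot C}).$$
This is an isomorphism, since the intersection form is unimodular. Combining this with (4) gives an exact sequence
$$0\to K_2(E_s(X))/K_2(E_s)\to\mathcal C(E_s)\to\tilde Z(E_s)^{\deg=0}\to0 .$$
For general E, take Galois invariants in this sequence and apply (B). ∎

### Passing to a model

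Write k = F(B), with B a smooth projective geometrically connected curve over a finite field F. By (D), X has a model 𝒳 → B that is smooth and projective over F. Put $G={\rm Gal}(\bar F/F)$, $K=\bar F(B)$ and $\bar{\mathcal X}=\mathcal X_{\bar F}$.

For each place v, write $k_v\otimes_F\bar F=\prod_{b\mid v}K_b$, where b runs through the points of $B(\bar F)$ over v. The field $K_b$ contains K and $k_v$. Its valuation ring $O_b$ is excellent and strictly henselian. Each σ ∈ G induces $k_v$-isomorphisms $K_b\to K_{\sigma b}$.

Define
$$\partial_b:\mathcal C(K_b)\to CH_1(\bar{\mathcal X}_b)$$
by sending (C, h) to the vertical part of the divisor of h on the closure of C in $\mathcal X_{O_b}$.

This map kills tame symbols. Indeed, the full tame symbol on $\mathcal X_{O_b}$ has total divisor zero, and its remaining terms are functions on components of the special fibre.

Suppose the fibre at b is smooth, and let ℒ be a line bundle on $\mathcal X_{O_b}$. The line ℒ[z] has a natural valuation, for which t[z] has valuation 0 whenever t generates ℒ along the closure of z. We claim that
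$${\rm val}\,\langle\mathcal L,\xi\rangle=-\deg(\mathcal L\cdot\partial_b\xi)\qquad(\xi\in\mathcal C(K_b)). \tag{5}$$

By additivity, assume that ℒ is very ample and ξ = (C, h). On the normalization of the closure of C, write div h = Z + Θ with Z horizontal and Θ vertical. Choose a section t of ℒ whose divisor H on this surface misses Z and contains no vertical component. This is possible because the residue field is infinite.

On the generic fibre, t[div h] then has valuation 0. The valuation of h(div t) is the intersection number
$$H\cdot{\rm div}\,h=H\cdot\Theta=\deg(\mathcal L\cdot\partial_b\xi).$$
This proves (5).

### The invariant class

By (E) there is a point x ∈ X(K). Tori over the C₁ field K have trivial H¹. So (4) shows that x lifts to some $\tilde x\in\tilde Z(K)$.

Spread out (A), the divisors in D and the framing of x over a finite separable extension of k. We obtain a finite G-stable set $\Sigma\subset B(\bar F)$ such that, for b ∉ Σ:

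1. all divisors in D are defined over $K_b$;
2. $\bar{\mathcal X}_b$ is a smooth rational surface, whose Picard group is generated by the restrictions of the closures $\bar d$ of the divisors d ∈ D;
3. each component $\tau_d$ of $\tilde x$ has valuation 0 with respect to $\mathcal O(\bar d)$.

Since Σ is G-stable, condition 3 also holds for every conjugate $\sigma\tilde x$.

For b ∈ Σ lying over v, Lemma 5.1 gives $\xi_b\in\mathcal C(K_b)$ with $\delta\xi_b=\tilde x-\tilde z_v$. Let $\bar x$ be the closure of x, and put
$$Y=\bar x+\sum_{b\in\Sigma}\partial_b\xi_b\ \in CH_1(\bar{\mathcal X}).$$

**Lemma 5.2.** *The class Y is G-invariant.*

*Proof.* Let σ ∈ G. By Lemma 5.1 there is $\eta\in\mathcal C(K)$ with $\delta\eta=\sigma\tilde x-\tilde x$. Taking the divisor of η on $\bar{\mathcal X}$ gives
$$\sigma\bar x-\bar x+\sum_{b\in B(\bar F)}\partial_b\eta=0\quad\text{in }CH_1(\bar{\mathcal X}). \tag{6}$$

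Let b ∉ Σ. By (5) and condition 3, $\partial_b\eta$ has intersection number zero with every $\bar d$. By condition 2 it is a numerically trivial divisor class on a smooth rational surface. Hence it is zero.

Let b ∈ Σ. The element $\tilde z_v$ is defined over $k_v$, so
$$\delta(\sigma\xi_{\sigma^{-1}b})=\sigma\tilde x-\tilde z_v=\delta(\xi_b+\eta).$$
By Lemma 5.1, the two arguments of δ differ by a tame symbol. Hence
$$\sigma(\partial_{\sigma^{-1}b}\,\xi_{\sigma^{-1}b})=\partial_b\xi_b+\partial_b\eta .$$
Summing over Σ and using (6) gives σY = Y. ∎

A smooth rational fibre of $\bar{\mathcal X}$ contains a very free rational curve and has trivial normal bundle. So (C) applies, and Y is algebraically equivalent to a one-cycle defined over F. This cycle has intersection number 1 with a geometric fibre, because Y does. Its restriction to X is a zero-cycle of degree 1. This proves Theorem 2. ∎

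The proof used only orthogonality to ${\rm Br}_1X$.

## 6. Proof of Theorem 1(a)

Let k be a global field of characteristic 2 and let n = 4. Let $(P_v)$ be an adelic point orthogonal to ${\rm Br}_1X$. Fix open neighbourhoods $\mathcal N_v$ of $P_v$, with $\mathcal N_v=X(k_v)$ outside a finite set $\Sigma_0$. We must find a k-point lying in every $\mathcal N_v$.

By §5 and (F), X has a rational point. Let e represent it, and use the notation of §3.

### Step 1: a global norm class

By (2), the hyperplane μ = 0 cuts each singular quadric in two planes. Each plane meets X in a conic. So we have conics $C_j$ indexed by the k-homomorphisms $j:L\to k_s$. If j and j′ extend $i:A\to k_s$, then
$${\rm div}(\mu_i/x_2)=C_j+C_{j'}-H,\qquad H=X\cap\{x_2=0\}.$$

Choose U as in §4, avoiding H and these conics. The group ${\rm Br}_1X$ is finite modulo constants, and evaluation is locally constant. We may therefore assume that each $P_v$ lies in $U(k_v)$.

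Apply Lemma 4.1. We have $\mu_i/x_2=c_i\,g_{C_j+C_{j'}-H}$ for constants $c_i$. By equivariance:

- the $c_i$ define an element $c\in A^*$;
- the $\psi_v(C_j)$ define an element of $L_v^*$, where $L_v=L\otimes k_v$;
- $\psi_v(H)$ lies in $k_v^*$.

Represent $P_v$ by the vector $y_v$ whose $x_2$-coordinate is $\psi_v(H)$. Then
$$\mu(y_v)\in c\,N(L_v^*)\qquad\text{for every }v. \tag{7}$$

### Step 2: local points of W

The vector $y_v\in M_0(k_v)$ is good. Apply Lemma 3.4 three times, and then Lemma 3.5. Use (7) and the fact that squares are norms. We obtain a point $(u,z)\in W^\circ(k_v)$ such that

- Ψ(u, z) is nonzero and represents a point of $\mathcal N_v$;
- $u(\theta)\in\gamma c\,N(L_v^*)$.

Both conditions are open, the second because L/A is étale. Since π is smooth, it is open on $k_v$-points. We may thus also arrange that u is separable.

Let $\Omega_v\subset W^\circ(k_v)$ be the nonempty open set defined by these three conditions. For $\zeta\in L_v$, let $u_\zeta$ be the polynomial of degree at most 4 with
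$$u_\zeta(\theta)=\gamma c\,N(\zeta).$$
The set of ζ with $u_\zeta\in\pi(\Omega_v)$ is open and nonempty.

### Step 3: a global polynomial

Choose a nonempty finite set of places $S\supset\Sigma_0$ so large that the following hold over the ring $O_S$ of S-integers:

- f has integral coefficients and unit discriminant;
- ε is integral, γ and c are units, and the change of coordinates in (1) is invertible over $O_S[\theta]$;
- the conic bundle of §3 extends over $\mathbf P^1_{O_S}$ and is smooth outside f = 0.

The lines of X are defined over $k_s$. By Chebotarev's theorem there is a place $v_0\notin S$ such that X contains a line over $k_{v_0}$.

Put $\mathcal A=O_{S\cup\{v_0\}}[\theta]$. By strong approximation, 𝒜 is dense in $\prod_{v\in S}A\otimes k_v$. So is 1 + β𝒜 for any $\beta\in A^*$. Choosing first $\beta\in\mathcal A\cap A^*$ and then α ∈ 1 + β𝒜, we find ζ = α + βω such that
$$u:=u_\zeta\in\pi(\Omega_v)\qquad\text{for all }v\in S.$$
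The polynomial u is separable of degree 4 and prime to f. Its coefficients lie in $O_{S\cup\{v_0\}}$.

### Step 4: the conics over the roots of u have points

Let E = k(a) be a field factor of k[s]/(u), and let $C_a$ be the smooth conic over s = a. We show that $C_a$ has a point at every place w of E. Let v be the place of k below w.

*Case v ∈ S.* This follows from $u\in\pi(\Omega_v)$.

*Case v = v₀.* The line on X gives a two-dimensional subspace on which $q_0+aq_1$ vanishes. Its intersection with $e^\perp$ has nonzero image in $e^\perp/e$. This gives a point of $C_a$.

*Case v ∉ S ∪ {v₀}.* If the reduction $\bar a\in\mathbf P^1(\kappa(w))$ is not a root of f, then $C_a$ has smooth reduction and so has a point.

Otherwise $\theta\mapsto\bar a$ defines a homomorphism 𝒜 → κ(w). Since u(a) = 0, we get
$$\alpha^2+\alpha\beta+\varepsilon\beta^2=0\quad\text{in }\kappa(w).$$
The images of α and β are not both zero, because α ∈ 1 + β𝒜. By (1), they give a smooth point on the reduction of $C_a$. It lifts by Hensel's lemma.

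The Hasse principle for conics now gives $C_a(E)\neq\emptyset$.

### Step 5: approximation

The fibre $\pi^{-1}(u)$ is the product, over the factors E, of the Weil restrictions of the punctured affine cones over the conics $C_a$. By Step 4 it is a smooth k-rational variety, so it satisfies weak approximation.

This fibre meets $\Omega_v$ for each v ∈ S. It therefore has a k-point lying in $\Omega_v$ for all v ∈ S. The image of that point under Ψ represents a point of X(k) lying in every $\mathcal N_v$. ∎

We have proved that X(k) is dense in $X(\mathbf A_k)^{{\rm Br}_1}$. Together with Lemma 3.3, this gives:

**Corollary 6.1.** *If n = 4 and the half-discriminant is irreducible, then X(k) is dense in $X(\mathbf A_k)$.*

## 7. Proof of Theorem 1(b)

We use the classical method of hyperplane sections, by induction on n ≥ 5.

First, every hyperplane section of X has finite singular locus. Indeed, a hyperplane tangent to X along a complete curve Z would give a nowhere vanishing section of
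$$N^\vee_{X/\mathbf P^n}(1)|_Z=\mathcal O_Z(-1)^2,$$
which is impossible. A hyperplane section is thus a complete intersection of dimension at least 2 with isolated singularities. It is geometrically normal and connected, hence geometrically integral.

The same argument applies to every smooth reduction of X. By the uniform Lang–Weil estimate and Hensel's lemma, there is a finite set of places S with the following property: for v ∉ S, every hyperplane section of $X_{k_v}$ has a $k_v$-point.

Fix an adelic point $(P_v)$ and open neighbourhoods $\mathcal N_v$ of its components. Enlarge S so that $\mathcal N_v=X(k_v)$ outside S. For v ∈ S, choose a hyperplane $H_v$ through $P_v$ that is transverse to X there. By the implicit function theorem, every hyperplane close to $H_v$ meets $\mathcal N_v$.

If n = 5, we impose one more local condition. By Lemma 3.2 and Hilbert's irreducibility theorem, some k-hyperplane $H_0$ has a section with irreducible separable half-discriminant. Its Galois group contains a 5-cycle. By Chebotarev's theorem, the half-discriminant stays irreducible over $k_{v_1}$ for some $v_1\notin S$. By Krasner's lemma, the same holds for every hyperplane close to $H_0$ at $v_1$.

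By weak approximation in the dual projective space, choose a k-hyperplane H satisfying these finitely many local conditions. By Bertini's theorem we may also require that Y = X ∩ H be smooth. Then Y has an adelic point in $\prod_v\mathcal N_v$.

The set Y(k) is dense in $Y(\mathbf A_k)$, by Corollary 6.1 if n = 5 and by induction if n > 5. Hence X(k) meets $\prod_v\mathcal N_v$. ∎
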